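\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\qq}{\mathfrak{q}}

\title{A Singly Exponential Bound in Greenberg's Approximation Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Take a system of equations of degree at most $d$ in $n$ variables over $\ZZ$,
with no assumption on its singularities. By Greenberg's theorem, a solution
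modulo a sufficiently high power of $p$ is close to a solution in $\ZZ_p$.
The known general bounds for the required exponent are doubly exponential
in $n$. We prove a singly exponential bound, and this order of growth cannot be
lowered. The precision is divided by at most $(2n)^{6n^2}d^n$, where the power
$d^n$ is optimal, and the additive loss is the valuation of an integer of singly
exponential length that does not depend on $p$. The main step shows that a
prime ideal can be replaced by the ideal obtained from a finitely generated
piece of small degree by closing under division. As applications, solubility
of polynomial equations in $\ZZ_p$ is in NEXP, and Artin's approximation
function in one variable has a singly exponential bound over every perfect field.
\end{abstract}

\noindent{\small
\textbf{2020 Mathematics Subject Classification:} 13B40, 11D88, 14G20, 14Q20\\
\textbf{Keywords:} Hensel's lemma, Greenberg's theorem, Artin function,
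$p$-adic solubility, localizability, Chow form}

\section{Introduction}

For one equation in one variable it is easy to say how accurate an approximate
solution has to be. Let $f\in\ZZ[X]$ be non-constant and without multiple
roots. The resultant $R$ of $f$ and $f'$ is a non-zero integer in the ideal
$(f,f')$. If $x\in\ZZ_p$ fulfils $v(f(x))>2v(R)$, where $v$ is the $p$-adic
valuation, then $v(f'(x))\le v(R)$, and Hensel's lemma produces a root of $f$
near $x$. If $f$ has multiple roots, one first passes to its square-free part.

Greenberg \cite{greenberg} proved that arbitrary systems behave in the same way:
an approximate solution is close to an exact one, and the loss of precision is
bounded by an affine function. For integer coefficients, Birch and McCann
\cite{birch} constructed an integer $\Delta\neq0$ such that solubility modulo
$p^{v(\Delta)+1}$ implies solubility in $\ZZ_p$, for every $p$. The size of
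$\Delta$ was studied by Chistov and Karpinski \cite{ck} and by Chistov
\cite{chistov22}, whose bound for $\log|\Delta|$ is doubly exponential in the
number $n$ of variables. Over $k[[t]]$, the existence of a bound depending only on
$n$ and the degree $d$ is due to Artin \cite{artin}, and its computability to
Lascar \cite{lascar}. Rond \cite{rond10} obtained a polynomial in $d$ whose degree
is exponential in $n$. To our knowledge these are the best general
estimates. Better ones exist in special cases such as isolated hypersurface
singularities, see \cite{hickel} and the survey \cite{rond18}.

Over algebraically closed fields, the effective Nullstellensatz \cite{kollar}
and the \L ojasiewicz inequality of Ji, Koll\'ar, and Shiffman \cite{jks} give
singly exponential bounds. The nearby solution that they provide, however, lies in
an extension field. The problem is whether singly exponential bounds persist
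if the solution has to lie in the given ring. Theorem~\ref{thm:main} shows that
they do.

The classical proof alternates between taking radicals and adding Jacobian
determinants, and the estimate for the degrees is raised to a power in every round.
We avoid this by an argument that loosely resembles one of Sch\"otz \cite{schoetz}. In his work on the
automatic commutativity of ordered rings, a representation of the whole ring is
replaced by three steps: restrict to a finitely generated subgroup, use closure
under division (localizability), and test the claim on extremal functionals,
which turn out to be multiplicative. Our rings carry no order, so his
theorem does not apply to them, but each step has a counterpart for ideals.
Of a prime ideal we keep only the elements of small degree, and we close these
under division. A test on extremal functionals, followed by a dimension count,
shows that for a suitable degree the result is prime and defines a variety that is
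smooth at the generic point of the original one. The count is of a type introduced
by Chardin and Philippon \cite{cp}. The loss of precision is then controlled by
Chow forms, following Nesterenko and Philippon \cite{np,philippon}.

Section~\ref{sec:prelim} contains the notation and the statement of the theorem,
and Section~\ref{sec:proof} its proof. Section~\ref{sec:app} treats $p$-adic
solubility and power series. We close with examples that show to what extent the
bounds are sharp.

\section{Preliminaries and Notation}\label{sec:prelim}

Throughout, $A$ is either $\ZZ$ or a perfect field, $K$ is its field of
fractions, and $S=K[X_1,\dots,X_n]$ with $n\ge1$. For a subset $I$ of $S$ we
write $I_{\le\nu}$ for the set of its elements of degree at most $\nu$.

\begin{definition}
Let $\pp$ be a prime ideal of $S$. An ideal $\mathfrak a\subseteq\pp$ is called
\emph{$\pp$-localizable} if $sg\in\mathfrak a$ with $s\in S\setminus\pp$ and
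$g\in S$ implies $g\in\mathfrak a$. The smallest $\pp$-localizable ideal that
contains $\pp_{\le\nu}$ is denoted by $\pp^{[\nu]}$, that is,
$\pp^{[\nu]}=S\cap\pp_{\le\nu}S_\pp$.
\end{definition}

A \emph{variety} is an irreducible, reduced, closed subvariety of $\PP^n_K$. As
$K$ is perfect, it is geometrically reduced. Prime ideals of $S$ correspond to
the varieties not contained in $\{X_0=0\}$. If the variety of $\pp$ has dimension
$r$ and degree $D$, then Chardin's inequality \cite{chardin}, which holds for
geometrically reduced equidimensional schemes, states that
\begin{equation}\label{eq:chardin}
 \dim_K S_{\le\nu}/\pp_{\le\nu}\le D\binom{\nu+r}{r}
 \qquad\text{for all }\nu\ge1.
\end{equation}

A variety $Y$ of dimension $r$ and degree $D$ has a \emph{Chow form}
$F_Y(u_0,\dots,u_r)$. This is a polynomial in the coefficients of $r+1$ linear
forms $u_i$, homogeneous of degree $D$ in each $u_i$ and symmetric up to sign.
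We take its coefficients in $A$, and coprime if $A=\ZZ$. The Chow form of $\PP^n$
is the determinant. We use two standard facts of elimination theory, see
\cite[Chs.~3 and 5]{np}.
\begin{itemize}
\item Let $u_1,\dots,u_r$ be linear forms over an algebraically closed extension
of $K$. Then $F_Y(\,\cdot\,,u_1,\dots,u_r)$ is non-zero if and only if these forms
have finitely many common zeros on $Y$. In this case
\begin{equation}\label{eq:factor}
 F_Y(u_0,u_1,\dots,u_r)=\gamma\prod_{j=1}^D u_0(y_j),
\end{equation}
where $\gamma\ne0$ and the $y_j$ are coordinate vectors of these zeros, possibly
with repetitions.
\item Let $H$ be a form of degree $e\ge1$ over $K$ that does not vanish on $Y$.
There is a non-zero polynomial $R(u_1,\dots,u_r)$ over $K$, of degree $eD$ in each
$u_i$, such that
\begin{equation}\label{eq:resultant}
 R(u_1,\dots,u_r)=\gamma^e\prod_{j=1}^D H(y_j)
 \qquad\text{and}\qquad
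 R=\alpha\prod_W F_W^{m_W}.
\end{equation}
The first identity holds whenever \eqref{eq:factor} does. In the second,
$\alpha\in K^\times$ and $W$ runs through the components of $Y\cap\{H=0\}$. For
$r\ge1$ the multiplicities $m_W\ge1$ fulfil $\sum_W m_W\deg W=eD$, and for $r=0$
the product over $W$ is empty. If $H$ has coefficients in $A$, then $\alpha\in A$
by Gauss's lemma.
\end{itemize}

By a \emph{complete valuation ring} $\OO$ we mean the valuation ring of a field
that is complete for a real-valued valuation $v$. The valuation of a tuple is
the minimum of the valuations of its entries. For a polynomial $g$ over $\ZZ$,
the sum of the absolute values of its coefficients is denoted by $\|g\|$.
All constants implied by $O(\cdot)$ are absolute.

\begin{theorem}\label{thm:main}
Let $f=(f_1,\dots,f_s)$ be a tuple of polynomials in $A[X_1,\dots,X_n]$ of degree
at most $d$, where $d\ge1$, and set
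\[
 a=(2n)^{6n^2}d^n.
\]
There is $\Delta\in A\setminus\{0\}$ with the following property. Whenever
$\OO\supseteq A$ is a complete valuation ring, $x\in\OO^n$, and $c\ge0$ is a real
number such that
\[
 v(f(x))>ac+v(\Delta),
\]
there exists $\xi\in\OO^n$ with $f(\xi)=0$ and $v(\xi-x)>c$.

If $A$ is a field, one can take $\Delta=1$. If $A=\ZZ$ and $\log\|f_i\|\le h$ for
all $i$, where $h\ge1$, one can take $\Delta$ with
\begin{equation}\label{eq:delta}
 \log|\Delta|\le\bigl((2n)^nd\bigr)^{O(n^2)}h.
\end{equation}
\end{theorem}

The number $s$ of equations does not enter. The case $c=0$ gives a criterion of
Birch--McCann type.

\begin{corollary}\label{cor:criterion}
Let $A=\ZZ$ and let $p$ be a prime. The system $f=0$ has a solution in $\ZZ_p^n$
if and only if it has a solution modulo $p^{v(\Delta)+1}$. If $p$ does not divide
$\Delta$, then every solution modulo $p$ lifts to $\ZZ_p^n$.
\end{corollary}

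\begin{corollary}
Write $|\cdot|=\exp(-v)$, and let $\operatorname{dist}(x)$ be the distance in the
maximum norm from $x\in\OO^n$ to the set of zeros of $f$ in $\OO^n$, or $1$ if
this set is empty. Then
$|\Delta|\operatorname{dist}(x)^a\le\max_i|f_i(x)|$.
\end{corollary}
\begin{proof}
If $\operatorname{dist}(x)>0$, apply Theorem~\ref{thm:main} with
$c=-\log\operatorname{dist}(x)$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

The theorem is trivial for $f=0$, so assume $f\ne0$. From now on we set
\[
 e=(2n^3)^nd.
\]

Let $B$ be a finite-dimensional commutative algebra over an algebraically closed
field. Its dual space $B^*$ is a $B$-module with $(b\varphi)(b')=\varphi(bb')$.
We call a non-zero functional $\varphi$ \emph{extremal} if $B\varphi$ is a minimal
non-zero submodule. In that case every $b\in B$ acts on $B\varphi$ by a scalar
$\chi(b)$, so $\varphi(bb')=\chi(b)\varphi(b')$. Hence $\varphi=\varphi(1)\chi$ is
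a multiple of a multiplicative functional. Every non-zero submodule of $B^*$
contains an extremal functional.

\begin{lemma}\label{lem:span}
Let $L$ be an algebraically closed field, and let
$g_1,\dots,g_m\in L[T_1,\dots,T_m]$ have degree at most $d'$. Let $B$ be the
product of the local rings of $L[T]/(g_1,\dots,g_m)$ at finitely many isolated
common zeros. Then $B$ is spanned by the polynomials of degree at most $m(d'-1)$.
\end{lemma}
\begin{proof}
The algebra $B$ is a finite-dimensional quotient of $L[T]$. Write
\[
 g_i(T)-g_i(T')=\sum_{l=1}^m\theta_{il}(T,T')(T_l-T_l')
 \qquad\text{with }\deg\theta_{il}\le d'-1,
\]
and let $\Theta$ be the image of $\det(\theta_{il})$ in $B\otimes_L B$. Cramer's
rule gives $(T_l-T_l')\Theta=0$ for all $l$. Therefore the map
\[
 \Phi\colon B^*\to B,\qquad \varphi\mapsto(\mathrm{id}\otimes\varphi)(\Theta)
\]
is $B$-linear. Each of its values is represented by a polynomial of degree at most
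$m(d'-1)$. As $\dim B^*=\dim B$, it suffices to show that $\Phi$ is injective.

A non-zero kernel would contain an extremal functional, hence a multiplicative
one. This is the evaluation at one of the chosen zeros $\zeta$, and its image is
$\det(\theta_{il}(T,\zeta))$. But
$g_i=\sum_l\theta_{il}(T,\zeta)(T_l-\zeta_l)$, and both $(g_i)$ and
$(T_l-\zeta_l)$ are regular sequences at $\zeta$. By Wiebe's lemma
\cite[Cor.~2.3.10]{bh}, the determinant of such a transition matrix generates the
socle of the local factor of $B$ at $\zeta$. In particular it is not zero.
\end{proof}

\begin{proposition}\label{prop:prime}
Let $\qq\ne0$ be a prime ideal of $S$ that is minimal among the prime ideals
containing $\qq_{\le d'}$. Then $\qq^{[\nu]}=\qq$ for $\nu=2n^2d'$.
\end{proposition}
\begin{proof}
We have to show that $\qq_{\le\nu}$ generates $\qq S_\qq$. After a purely
transcendental extension of $K$, the ideal stays prime and geometrically reduced,
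and the claim descends by faithful flatness. So we may assume that $K$ is infinite.

Let $m$ be the height of $\qq$, let $r=n-m$, and let $D$ be the degree of its
variety. After a general linear change of coordinates, the residue field of
$\qq$ has degree $D$ over $L=K(X_1,\dots,X_r)$. Thus $S_\qq$ is the localization of
$L[X_{r+1},\dots,X_n]$ at a maximal ideal. General elements $g_1,\dots,g_m$ of
$\qq_{\le d'}$ form a system of parameters of $S_\qq$. By Lemma~\ref{lem:span},
applied over the algebraic closure of $L$, the algebra $S_\qq/(g_1,\dots,g_m)$ is
spanned over $L$ by the monomials in $X_{r+1},\dots,X_n$ of degree at most
$\sigma=m(d'-1)$.

The same monomials span the quotient $B=S_\qq/\qq_{\le\nu}S_\qq$. If $\mu$ is the
length of $B$, then $\mu D$ of them form an $L$-basis. Multiply these by all
monomials in $X_1,\dots,X_r$ of degree at most $\nu-\sigma$. The products lie in
$S_{\le\nu}$ and are linearly independent over $K$ in $B$, hence also modulo
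$\qq_{\le\nu}$. Now \eqref{eq:chardin} yields
\[
 \mu D\binom{\nu-\sigma+r}{r}\le D\binom{\nu+r}{r}.
\]
It follows that
\[
 \frac1\mu\ge\prod_{i=1}^r\Bigl(1-\frac{\sigma}{\nu+i}\Bigr)
 \ge1-\frac{r\sigma}{\nu}>\frac12 .
\]
So $\mu=1$, which is the claim.
\end{proof}

\begin{corollary}\label{cor:smooth}
Let $\pp$ be any prime ideal of $S$ that contains $f_1,\dots,f_s$. There is an
integer $\nu$ with $d\le\nu\le e/n$ such that $\qq=\pp^{[\nu]}$ is prime and the
following holds, where $m\ge1$ is the height of $\qq$. Every basis of
$\pp_{\le\nu}$ contains elements $G_1,\dots,G_m$ whose Jacobian matrix has an
$m\times m$ minor $J\notin\pp$. In particular $f_1,\dots,f_s\in\qq$ and
$\deg J\le e$.
\end{corollary}
\begin{proof}
For $0\le i\le n$ set $e_i=(2n^3)^id$, and let $m_i$ be the least height of a prime
ideal between $\pp_{\le e_i}$ and $\pp$. Then $1\le m_0\le\dots\le m_n\le n$, so
$m_i=m_{i+1}$ for some $i<n$. Call this number $m$, and choose a prime ideal $\qq$
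of height $m$ with
\[
 \pp_{\le e_{i+1}}\subseteq\qq\subseteq\pp .
\]
The ideals $\pp$ and $\qq$ have the same elements of degree at most $e_{i+1}$.
Since $m=m_i$, the ideal $\qq$ is minimal among the primes containing
$\qq_{\le e_i}$.

Set $\nu=2n^2e_i=e_{i+1}/n$. By Proposition~\ref{prop:prime} and Nakayama's lemma,
every basis of $\pp_{\le\nu}=\qq_{\le\nu}$ contains generators $G_1,\dots,G_m$ of
$\qq S_\qq$. As $K$ is perfect, the Jacobian criterion gives a minor $J\notin\qq$.
Its degree is at most $n\nu=e_{i+1}$, so $J\notin\pp$. Consequently
$(G_1,\dots,G_m)S_\pp$ is a prime ideal of height $m$. It is contained in
$\pp_{\le\nu}S_\pp\subseteq\qq S_\pp$, so these three ideals coincide and
$\qq=\pp^{[\nu]}$.
\end{proof}

\begin{remark}
The map $\Phi$ in Lemma~\ref{lem:span} is the duality isomorphism of Scheja and
Storch \cite{ss}. Lower bounds for the Hilbert function of an isolated component,
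and their use for interpolation as in Proposition~\ref{prop:prime}, go back to
\cite{cp}. Comparing two consecutive ideals of equal height is a device from the
theory of zero estimates, see \cite{np}. Smooth covers with bounds that are
doubly exponential in $n$ were constructed by Chistov \cite{chistov03}. For us
it is essential that the bound in Corollary~\ref{cor:smooth} is independent of the
degree of $\pp$, so that it does not deteriorate when the corollary is used
repeatedly.
\end{remark}

For the next two statements, fix $\OO$ and $x\in\OO^n$. Let $\Omega$ be a complete,
algebraically closed valued extension of the fraction field of $\OO$, again with
real values. We choose it to contain elements $z_{il}$, $0\le i,l\le n$, of
valuation $0$ whose residues are algebraically independent over the residue
field of $\OO$. Points of $\PP^n(\Omega)$ are always represented by vectors $y$
with $v(y)=0$. For such a point and for a variety $Y$ we set
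\[
 \delta(y)=\min_{1\le l\le n}v(y_l-x_ly_0)
 \qquad\text{and}\qquad
 \rho(Y)=\sup_{y\in Y(\Omega)}\delta(y).
\]
Both numbers lie in $[0,\infty]$. If $\delta(y)>0$, then $y_0$ is a unit, and $y$
is an affine point with $v(y-x)=\delta(y)$. Forms are evaluated at $x$ by setting
$X_0=1$.

\begin{proposition}\label{prop:lift}
Let $\pp$, $G=(G_1,\dots,G_m)$, and $J$ be as in Corollary~\ref{cor:smooth}, with
coefficients of $G$ in $A$. Let $Y$ be the variety of $\pp$ and $c\ge0$. If
$\rho(Y)>2c$ and $\rho(Y)>2v(J(x))$, then there is $\xi\in\OO^n$ with $f(\xi)=0$
and $v(\xi-x)>c$.
\end{proposition}
\begin{proof}
Set $\kappa=v(J(x))$. Choose a real number $\eta>2\max\{\kappa,c\}$ and an affine
point $y\in Y(\Omega)$ with $v(y-x)\ge\eta$. We may assume that $J$ belongs to the
first $m$ variables, and we split $x=(x',x'')$ and $y=(y',y'')$ accordingly.

Let $B$ be one of the complete rings $\OO$, $\OO_\Omega$, or
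$\OO_\Omega\langle\tau\rangle$. The last one is the ring of power series whose
coefficients tend to zero, with the Gauss valuation. For $b\in B^n$ with
$v(b-x)\ge\eta$ we have $v(G(b))\ge\eta$, and $J(b)$ is $J(x)$ times a unit.
Hensel's lemma gives a unique zero $b^*\in B^n$ of $G$ that has the same last
$n-m$ coordinates as $b$ and fulfils $v(b^*-b)>\kappa$. Moreover,
$v(b^*-b)\ge\eta-\kappa$. Indeed, substitute $b^*=b+(J(b)w,0)$ and multiply by the
adjugate of the Jacobian matrix. The equation becomes $w=w_0+Q(w)$, where
$v(w_0)\ge\eta-2\kappa>0$ and $Q$ is a polynomial map over $B$ without constant or
linear terms, and this is solved by contraction.

For $B=\OO$ and $b=x$ we obtain $\xi\in\OO^n$ with $G(\xi)=0$ and
$v(\xi-x)\ge\eta-\kappa>c$. For $b=(x',y''+\tau(x''-y''))$ we obtain a zero
$\psi(\tau)$ of $G$ over $\OO_\Omega\langle\tau\rangle$. By uniqueness,
$\psi(0)=y$ and $\psi(1)=\xi$.

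It remains to show that $f(\xi)=0$. As $J(y)\neq0$, the local ring of
$\Omega[X]/(G)$ at $y$ is a regular domain of dimension $n-m$. Its quotient by
$\qq$ has the same dimension, because the zero set of $\qq$ over $\Omega$ is
equidimensional and contains $y$. So $\qq$ maps to zero in this local ring.
Hence there is $g\in\Omega[X]$ with $g(y)\ne0$ and $gf_i\in(G)$ for all $i$. Then
$g(\psi)f_i(\psi)=0$ and $g(\psi)\neq0$ in the domain $\Omega\langle\tau\rangle$.
Thus $f_i(\psi)=0$, and we evaluate at $\tau=1$.
\end{proof}

If Proposition~\ref{prop:lift} does not apply because $J(x)$ is small, we will
intersect $Y$ with $\{J=0\}$. To measure the effect, consider the generic linear
forms through $x$,
\[
 \ell_i=\sum_{l=1}^n z_{il}(X_l-x_lX_0),\qquad 0\le i\le n,
\]
and define $\lambda(Y)=v(F_Y(\ell_0,\dots,\ell_r))\in[0,\infty]$ for a variety $Y$
of dimension $r$. Any other $r+1$ of the forms $\ell_i$ give the same value. Note
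that $\lambda(\PP^n)=\infty$. The following lemma is a non-archimedean form of
estimates of Nesterenko and Philippon, see \cite[Ch.~3]{np} and \cite{philippon}.

\begin{lemma}\label{lem:metric}
Every variety $Y$ fulfils $\lambda(Y)\le(n+1)\rho(Y)\deg Y$. Moreover, let $H$ be
a form of degree $e$ over $A$ that does not vanish on $Y$, and set
$\Lambda=v(\alpha)+\sum_W m_W\lambda(W)$ in the notation of \eqref{eq:resultant}.
Then
\[
 \Lambda\ge\min\{v(H(x)),\lambda(Y)\},
\]
and $2\Lambda\ge\lambda(Y)$ if $2v(H(x))\ge\rho(Y)$.
\end{lemma}
\begin{proof}
Let $r=\dim Y$ and $\ell_i'=\ell_i+z_{i0}X_0$. The coefficients of the $\ell_i'$
have algebraically independent residues, and some coefficient of $F_Y$ is a unit
of $\OO$. So $v(F_Y(\ell_0',\dots,\ell_r'))=0$.

Replace the $\ell_i'$ by the $\ell_i$, one at a time. In step $i$, the other $r$
forms have finitely many common zeros on $Y$, since they are generic members of
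linear systems with no base point other than $x$. Apply \eqref{eq:factor} to the
$i$-th argument. The $y_j$ can be taken algebraic over the field generated by
$\OO$ and the $z_{i'l}$ with $i'\ne i$. Therefore $v(\ell_i'(y_j))=0$ and
$v(\ell_i(y_j))=\delta(y_j)$. Each step thus increases the valuation by at most
$\rho(Y)\deg Y$, which proves the first claim.

Now use \eqref{eq:factor} with $u_i=\ell_i$ for $1\le i\le r$. Gauss's lemma gives
$v(\gamma)\ge0$, and as before
\[
 \lambda(Y)=v(\gamma)+\sum_j\delta(y_j).
\]
For every point $y$ we have $v(H(y)-y_0^eH(x))\ge\delta(y)$. So
\eqref{eq:resultant} yields
\[
 \Lambda=e\,v(\gamma)+\sum_j v(H(y_j))
 \ge v(\gamma)+\sum_j\min\{v(H(x)),\delta(y_j)\}.
\]
The remaining claims follow by comparing these two formulas.
\end{proof}

The last preparation is only needed for the size of $\Delta$.

\begin{lemma}\label{lem:height}
Let $A=\ZZ$ and let $Y$ be the variety of a prime ideal $\pp$ of $S$. Assume
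$D=\deg Y\le e^n$ and $\log\|F_Y\|\le\beta$, where $\beta\ge1$.
\begin{enumerate}
\item For $1\le\nu\le e$, the space $\pp_{\le\nu}$ has a basis of integer
polynomials $g$ with $\log\|g\|\le e^{O(n)}\beta$.
\item If the integer form $H$ in \eqref{eq:resultant} has degree $e$ and
$\log\|H\|\le\beta$, then $\log|\alpha|$ and all $\log\|F_W\|$ are at most
$e^{O(n)}\beta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $r=\dim Y$. We use the following properties of the Mahler measure
$\mathrm M$, see \cite[Sec.~1.6]{bg}. It is multiplicative, and it is at least $1$
on non-zero integer polynomials. It fulfils
$\mathrm M(g)\le\|g\|\le2^{k}\mathrm M(g)$, where $k$ is the sum of the partial
degrees of $g$. The measure of a linear form is at least the absolute value of
each of its coefficients.

(1) Consider all tuples $u_1,\dots,u_r$ with integer coefficients in $[0,2eD]$ for
which $F_Y(\,\cdot\,,u_1,\dots,u_r)\ne0$. Let $\Sigma\subseteq Y(\overline\QQ)$ be
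the set of all points that occur in the corresponding factorizations
\eqref{eq:factor}. By Gauss's lemma and the properties just listed, each point of
$\Sigma$ has absolute logarithmic Weil height at most
$\beta'=\beta+nD\log(2eD)$.

A form $g$ of degree $\nu$ over $\overline\QQ$ that vanishes on $\Sigma$ vanishes on
$Y$. Otherwise take a geometric component of $Y$ on which $g$ does not vanish.
Multiply the polynomial $R$ of \eqref{eq:resultant} for this component and $g$ by
a non-zero coefficient of $F_Y$ with respect to $u_0$. The product is non-zero and
has partial degrees at most $2eD$, so it is non-zero at one of the tuples above.
This gives a point of $\Sigma$ at which $g$ does not vanish.

After homogenization, $\pp_{\le\nu}\otimes\overline\QQ$ is therefore the kernel
of the matrix that evaluates the $N=\binom{n+\nu}{n}\le(2e)^n$ monomials of degree
$\nu$ on $\Sigma$. Keep a maximal independent set of rows. The projective point
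formed by their maximal minors has height at most $N\nu\beta'+\log N!$. It is a
rational point, because the kernel is defined over $\QQ$. Represent it by coprime
integers. Cramer's rule gives a basis of the kernel whose non-zero entries are,
up to sign, among these integers. This proves (1).

(2) If all coefficients of $u_1,\dots,u_r$ lie on the complex unit circle and
\eqref{eq:factor} holds, then
$|\gamma|\prod_j\|y_j\|_\infty\le\|F_Y\|$. So \eqref{eq:resultant} implies
\[
 |\alpha|\prod_W\mathrm M(F_W)^{m_W}=\mathrm M(R)\le\|F_Y\|^e\,\|H\|^D.
\]
All factors on the left are at least $1$, and
$\|F_W\|\le2^{(n+1)^2eD}\mathrm M(F_W)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first construct a finite tree of varieties that depends only on $f$. Its root
is $\PP^n$. A node contained in $\{X_0=0\}$ is a leaf. For any other node $Y$, with
prime ideal $\pp$, we define a form $H_Y$ over $A$ that does not vanish on $Y$:
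\begin{itemize}
\item If some $f_i\notin\pp$, let $H_Y$ be the homogenization of $f_i$ to degree $e$.
\item Otherwise apply Corollary~\ref{cor:smooth} with a basis that has
coefficients in $A$, and let $H_Y$ be the homogenization of $J$ to degree $e$.
For $A=\ZZ$ we use the basis of Lemma~\ref{lem:height}.
\end{itemize}
The children of $Y$ are the components of $Y\cap\{H_Y=0\}$, and $\alpha_Y$ is the
constant in \eqref{eq:resultant}. The nodes at depth $j$ have dimension $n-j$, and
the sum of their degrees is at most $e^j$. Set
\[
 \Delta=\Bigl(\prod_Y\alpha_Y\Bigr)^{2(4e)^n}.
\]
If $A$ is a field, then $v(\Delta)=0$ for every $\OO$, and $\Delta$ may be replaced
by $1$. If $A=\ZZ$, apply Lemma~\ref{lem:height} on each of the $n+1$ levels. Its
first part, together with $\log\|f_i\|\le h$, bounds $\log\|H_Y\|$. Its second part
then bounds $\log|\alpha_Y|$ and the Chow forms of the children. Each level
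multiplies the bound by $e^{O(n)}$, so $\log|\alpha_Y|\le e^{O(n^2)}h$. There are
at most $(n+1)e^n$ nodes, and \eqref{eq:delta} follows.

Now let $\OO$, $x$, and $c$ be as in the theorem, and assume that there is no
$\xi$ with the stated properties. Set $T=v(f(x))$, $w=\sum_Yv(\alpha_Y)$, and
\[
 b_j=(4e)^{n-j}\bigl(2(n+1)c+2w\bigr),\qquad0\le j\le n.
\]
Since $2(n+1)(4e)^n=2(n+1)4^n(2n^3)^{n^2}d^n\le a$, the hypothesis gives $T>b_0$.
We prove by descending induction on $j$ that
\begin{equation}\label{eq:induction}
 \lambda(Y)\le b_j\deg Y\qquad\text{for all nodes $Y$ at depth $j$.}
\end{equation}

If $\rho(Y)\le2c$, this follows from the first claim of Lemma~\ref{lem:metric}.
That case includes the nodes in $\{X_0=0\}$, for which $\rho(Y)=0$. So let
$\rho(Y)>2c$, and let $\Lambda$ be the number that Lemma~\ref{lem:metric} attaches
to $H_Y$. If $H_Y$ comes from some $f_i$, then $v(H_Y(x))\ge T$. If it comes from
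$J$, then $2v(H_Y(x))\ge\rho(Y)$ by Proposition~\ref{prop:lift} and our assumption.
In both cases Lemma~\ref{lem:metric} shows that
\[
 \min\{T,\lambda(Y)\}\le2\Lambda .
\]
For $j=n$ there are no children, and $2\Lambda\le2w\le b_n\deg Y$. For $j<n$ the
induction hypothesis and $2w\le b_{j+1}$ give
\[
 2\Lambda\le2w+2e\,b_{j+1}\deg Y\le b_j\deg Y.
\]
As $b_j\deg Y\le b_je^j\le b_0<T$, the minimum must be $\lambda(Y)$. This proves
\eqref{eq:induction}. For $j=0$ it contradicts $\lambda(\PP^n)=\infty$.
\end{proof}

\section{Applications}\label{sec:app}

\subsection{Solubility in $p$-adic integers}

Consider the following decision problem. The input is a prime $p$ and a finite
system of integer polynomials, given as lists of monomials. All numbers, including
$p$ and the exponents, are written in binary. One has to decide whether the system
has a zero in $\ZZ_p^n$. A doubly exponential bound for $\log|\Delta|$ provides
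witnesses of doubly exponential length for this problem.
Theorem~\ref{thm:main} removes one exponential.

\begin{theorem}\label{thm:nexp}
Solubility of polynomial equations in $\ZZ_p$ is in NEXP, uniformly in $p$. In
particular it is decidable in singly exponential space. The same holds for the
existence of a non-trivial zero over $\QQ_p$ of a system of integer forms.
\end{theorem}
\begin{proof}
The numbers $n$, $\log d$, and $h$ are polynomially bounded in the length of the
input. By \eqref{eq:delta} one can write down an integer $N>\log_2|\Delta|$ that is
exponential in a polynomial of this length. Guess $x\in(\ZZ/p^N\ZZ)^n$ and check
$f(x)=0$, computing powers by repeated squaring. This takes exponential time and
is correct by Corollary~\ref{cor:criterion}. A system of forms has a non-trivial
zero over $\QQ_p$ if and only if it has a zero over $\ZZ_p$ with one coordinate
equal to $1$.
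\end{proof}

By Corollary~\ref{cor:criterion}, the number of primes $p$ at which some solution
modulo $p$ fails to lift is also singly exponential, namely at most
$\log_2|\Delta|$.

\subsection{Power series}

For $A=k$ and $\OO=k[[t]]$, Theorem~\ref{thm:main} says that a $c$-jet on the
scheme $\{f=0\}$ extends to an arc as soon as it extends to an $ac$-jet. Equations
that involve $t$ reduce to this case.

\begin{theorem}\label{thm:artin}
Let $k$ be a perfect field, let $f_1,\dots,f_s\in k[t,X_1,\dots,X_n]$ have total
degree at most $d$, and let $c\ge1$ be an integer. If $x\in k[[t]]^n$ fulfils
\[
 \operatorname{ord}_tf(t,x)>(2n+2)^{6(n+1)^2}d^{\,n+1}c,
\]
then there is $\xi\in k[[t]]^n$ with $f(t,\xi)=0$ and $\xi\equiv x\bmod t^{c+1}$.
\end{theorem}
\begin{proof}
Treat $t$ as a further unknown and apply Theorem~\ref{thm:main} to the approximate
solution $(t,x)$. This gives a zero $(\tau,y)$ of $f$ that is congruent to $(t,x)$
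modulo $t^{c+1}$. Since $c\ge1$, there is a $k$-automorphism $\theta$ of $k[[t]]$
with $\theta(\tau)=t$, and it is the identity modulo $t^{c+1}$. Take
$\xi=\theta(y)$.
\end{proof}

As in Theorem~\ref{thm:nexp}, it follows that solubility in $\FF_q[[t]]$ of
equations over $\FF_q[t]$ is in NEXP for every finite field $\FF_q$.

\section{On the sharpness of the bounds}

The familiar example of iterated powers shows that one exponential is necessary.

\begin{example}
Let $\OO=\ZZ_p$ and
\[
 f=(X_1^d,\;X_1-X_2^d,\;\dots,\;X_{n-1}-X_n^d).
\]
The only zero of $f$ is $0$. For an integer $c\ge1$, the point with coordinates
$x_i=p^{cd^{n-i}}$ has $v(x)=c$ and $v(f(x))=cd^n$. Letting $c$ grow, we see that
the conclusion of Theorem~\ref{thm:main} requires $a\ge d^n$, whatever $\Delta$ is.

Now add the equation $X_n-p^c=0$. The new system has $h=O(c\log p)$. It has no
zero, but it is soluble modulo $p^{cd^n}$. Hence every admissible $\Delta$ fulfils
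$\log|\Delta|\ge d^nc\log p$.
\end{example}

Thus, for each fixed $n$, the best constant $a$ has exact order $d^n$. For each
fixed $d\ge2$, both $a$ and $h^{-1}\log|\Delta|$ grow singly exponentially in $n$ in
the worst case. We do not know whether the factor $(2n)^{6n^2}$ can be replaced by
$2^{O(n)}$, or the exponent $O(n^2)$ in \eqref{eq:delta} by $O(n)$. Our results
concern equations over the valuation ring. They do not cover systems with
additional conditions $g\ne0$, and hence not the existence of $\QQ_p$-points on
affine varieties.

\end{document}
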